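# The Euler–Korteweg equations as a hydrodynamic limit of Newtonian particles at fixed density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the Euler–Korteweg equations of capillary fluids, in every dimension, from Newton's equations for identical particles. There is no noise and no friction, and the number of particles per interaction volume stays fixed. A pair potential with zero integral, independent of the number of particles, produces the capillary force. A weak additional interaction produces any smooth pressure law, monotone or not. For a fixed pair potential with positive integral, the same proof gives the compressible Euler equations with quadratic pressure. Our potentials have nonnegative, compactly supported Fourier transform, the initial states are cold, and the density must exceed a threshold that depends on the limiting flow. The main step is a stability estimate for a weakly hyperbolic nonlocal system, based on wave action instead of energy.

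## 1. Introduction

This paper concerns the microscopic origin of the Euler–Korteweg system

$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_tu+u\cdot\nabla u+\nabla\big(a\rho+F'(\rho)-\kappa\Delta\rho\big)=0 \tag{EK}
$$

on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, $d\ge1$. We always assume one of the following:

- $\kappa>0$, $a\ge0$, and $F\in C^\infty(\mathbb R)$ is arbitrary;
- $\kappa=0$, $a>0$, and $F=0$.

The pressure is $a\rho^2/2+\rho F'-F$. The first case is Korteweg's model of capillarity [16], and it includes non-monotone pressures of van der Waals type. Its Cauchy theory is developed in [2, 3]. The second case is the compressible Euler system with quadratic pressure.

A classical problem, going back to Morrey [19], is to obtain fluid equations from Newton's law with a fixed pair potential at a fixed density, by rescaling only space and time. For $d\ge2$, the derivations we know change this setting in some way. Olla, Varadhan and Yau [22] add a noise and modify the kinetic energy. Deng, Hani and Ma [8] treat a dilute gas. Oelschläger [21] and Franz and Wendland [13] obtain the Euler equations with quadratic pressure from cold data, but the number of particles per interaction volume tends to infinity. The limits in [15, 24] concern long-range forces. At fixed density and zero temperature, E and Ming [10] and Ortner and Theil [23] derive elastodynamics. They assume a lattice stability condition that gives a positive shear modulus, and so excludes fluids.

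Less is known about capillarity. The Korteweg force has been obtained from kinetic equations by expansions, see [14], and rigorously from nonlocal viscous continuum models [5]. For overdamped dynamics, Elbar and Fernández-Jiménez [11] approximate a fourth-order equation by deterministic particles, whose number is at least exponential in the inverse range. The high-friction limit of a nonlocal Euler–Korteweg system is studied in [12]. We know of no derivation of (EK) with $\kappa>0$ from Newtonian particles in dimension $d\ge2$, in any scaling. Here we give one at fixed density.

Let us describe the particles. As in [11], we write a mollified Dirichlet energy as the pair energy of a doubly mollified kernel with zero integral. Given a mollifier $\theta_\varepsilon$ of width $\varepsilon$, set

$$
V_\varepsilon=(a-\kappa\Delta)\,\theta_\varepsilon*\theta_\varepsilon,\qquad \mathcal U_\varepsilon[\mu]=\frac12\int V_\varepsilon*\mu\,d\mu+\int F(\theta_\varepsilon*\mu)\,dx .
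$$

The last term is a pair interaction if $F$ is quadratic, and otherwise a many-body interaction of the type used in [17]. With $\mu=\frac1N\sum_i\delta_{x_i}$, Newton's equations for the potential energy $N\mathcal U_\varepsilon[\mu]$ are

$$
\ddot x_i=\mathfrak F_\varepsilon[\mu](x_i),\qquad \mathfrak F_\varepsilon[\mu]=-\nabla\big(V_\varepsilon*\mu+\theta_\varepsilon*F'(\theta_\varepsilon*\mu)\big). \tag{N}
$$

The forces are smooth and bounded, so solutions are global. The microscopic density is $n=N\varepsilon^d$.

When $n$ is fixed, no law of large numbers replaces the sum over particles by an integral. We use kernels with compactly supported Fourier transform. As Sütő observed [26], all sufficiently dense lattices of a given density then have the same energy, so a bounded shear costs nothing. These are the *stealthy* potentials of [27].

The price is a loss of stability. The energy arguments of [21, 13] bound derivatives of the Fourier transform of the kernel by the transform itself, which is impossible when it has compact support. In our setting the frequency of sound waves vanishes at the edge of the Fourier support, and the flow carries wave vectors across this edge. The linearised problem is thus only weakly hyperbolic, and such problems can lose arbitrarily many derivatives [7]. We show that for our kernels the loss is smaller than any power of $1/\varepsilon$.

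### 1.1. Main results

**Definition 1.1** (Band-limited mollifier). A function $\theta:\mathbb R^d\to\mathbb R$ is admissible if $\hat\theta(0)=1$ and

$$
\hat\theta(k)=b(k)\exp\big(-(1-|k|^2)^{-\gamma}\big)\quad\text{for }|k|<1,\qquad \hat\theta(k)=0\quad\text{for }|k|\ge1,
$$

where $\gamma>1$ and $b\in C^\infty(\mathbb R^d)$ is radial and positive. We fix such a $\theta$, and let $\theta_\varepsilon$ be the function on $\mathbb T^d$ with Fourier coefficients $\hat\theta(\varepsilon k)$, $k\in2\pi\mathbb Z^d$.

**Definition 1.2** (Smooth flow). A smooth flow is a pair $(\rho,u)\in C^\infty([0,T]\times\mathbb T^d)$ with $\rho>0$, $\int\rho=1$ and $\partial_t\rho+\operatorname{div}(\rho u)=0$. A family of flows is uniformly smooth if $\rho$, $1/\rho$ and $u$ are bounded in $C^\infty$.

Write $D_t=\partial_t+u\cdot\nabla$. We linearise the nonlocal equation $D_tu=\mathfrak F_\varepsilon[\rho]$ in terms of a displacement $\xi$, a velocity perturbation $w$ and a density perturbation $r$. With a source $f$, this gives

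$$
\begin{cases}D_t\xi=Du\,\xi+w,\qquad r=-\operatorname{div}(\rho\xi),\\ D_tw=-Du\,w-\nabla(G+K)r+f,\\ \xi(0)=w(0)=0,\end{cases} \tag{L}
$$

where

$$
G=(a-\kappa\Delta)\vartheta(D)^2,\qquad K=\vartheta(D)\,c\,\vartheta(D),\qquad \vartheta(k)=\hat\theta(\varepsilon k).
$$

Here $c(t,x)$ is a smooth function, and $c=0$ if $\kappa=0$.

**Theorem 1.3** (Stability of the nonlocal problem). *Let $(\rho,u)$ range over a uniformly smooth family of flows, and $c$ over a bounded set of $C^\infty$. Put*

$$
M=(\log 1/\varepsilon)^{\frac{\gamma+1}{2\gamma}} .
$$

*There is $C$ such that, for all small $\varepsilon$, every smooth solution of* (L) *satisfies*

$$
\|r(t)\|_{H^{-1}}\le e^{CM}\int_0^t\|f\|_{L^2}\,dt',\qquad 0\le t\le T .
$$

Since $\gamma>1$, we have $e^{CM}=\varepsilon^{-o(1)}$. The next result links the local and nonlocal equations. From now on

$$
\varepsilon_*=\varepsilon^{10d+20}.
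$$

**Proposition 1.4** (Nonlocal approximation). *Let $(\rho,u)$ be a smooth flow solving* (EK). *For small $\varepsilon$ there are uniformly smooth flows $(\rho^\varepsilon,u^\varepsilon)$ with the same initial data such that, in $C^\infty$,*

$$
(\rho^\varepsilon,u^\varepsilon)=(\rho,u)+O(\varepsilon^2),\qquad \partial_tu^\varepsilon+u^\varepsilon\cdot\nabla u^\varepsilon=\mathfrak F_\varepsilon[\rho^\varepsilon]+O(\varepsilon_*).
$$

We now turn to the particles.

**Definition 1.5** (Prepared data). Initial data for (N), with empirical measure $\mu_0$, are $B$-prepared for $(\rho_0,u_0)$ if

$$
|\hat\mu_0(k)-\hat\rho_0(k)|\le\varepsilon_*\quad\text{for }|k|\le B/\varepsilon,\qquad \max_i|\dot x_i(0)-u_0(x_i(0))|\le\varepsilon_* .
$$

No lattice structure is required.

**Theorem 1.6** (Particle limit). *Let $(\rho,u)$ be a smooth flow solving* (EK) *on $[0,T]$, with initial data $(\rho_0,u_0)$. Let $X(t,y)$ be the flow map of $u$, and fix $B>2\sup_{t,y}|D_yX|$.*

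*(i) There are $C,\varepsilon_0>0$ such that, for $\varepsilon<\varepsilon_0$, any $N$ and any $B$-prepared data, the solution of* (N) *satisfies*

$$
\sup_{0\le t\le T}\max_i\Big(|x_i(t)-X(t,x_i(0))|+|\dot x_i(t)-u(t,x_i(t))|\Big)\le C\varepsilon^2 . \tag{1.1}
$$

*Moreover, for every $\varphi\in C^\infty(\mathbb T^d\times\mathbb R^d)$,*

$$
\sup_{0\le t\le T}\Big|\frac1N\sum_i\varphi(x_i,\dot x_i)-\int\varphi(x,u)\,\rho\,dx\Big|\le C_\varphi\varepsilon^2 . \tag{1.2}
$$

*(ii) There is $n_0$, depending only on $\rho_0$ and $B$, such that $B$-prepared data exist whenever $\varepsilon$ is small, $N$ is a $d$-th power, and $N\varepsilon^d\ge n_0$.*

In microscopic units, the two basic cases involve a potential that does not depend on $N$.

**Corollary 1.7** (Fixed potential and fixed density). *In the setting of Theorem 1.6, let $F=0$ and fix $n\ge n_0$. Let $N\to\infty$ along $d$-th powers, and put $\varepsilon=(n/N)^{1/d}$. On the torus of side $1/\varepsilon$ consider*

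$$
\frac{d^2q_i}{d\tau^2}=-\sum_{j}\nabla V^{\rm per}(q_i-q_j),
$$

*where $V^{\rm per}$ is the periodisation of $V$. Set $x_i=\varepsilon q_i$, and assume one of the following:*

- *$a=0$, $\hat V=\kappa|k|^2\hat\theta^2$ and $t=\sqrt n\,\varepsilon^2\tau$;*
- *$\kappa=0$, $\hat V=a\hat\theta^2$ and $t=\sqrt n\,\varepsilon\tau$.*

*Then, for $B$-prepared data,* (1.1) *and* (1.2) *hold with error $O(N^{-2/d})$.*

In the first case $\int V=0$ and $\kappa=-\frac1{2d}\int|x|^2V$. In the second, $a=\int V$.

**Remark 1.8.** The solution may be large and rotational, and $T$ is any time up to which it is smooth and $\rho$ is positive. There are three restrictions: the potentials are band-limited, the data are cold to a high polynomial accuracy, and $n_0$ depends on the deformation of the flow up to time $T$. In particular, we do not treat positive temperature. The exponent in $\varepsilon_*$ has not been optimised.

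### 1.2. Structure of the paper

Section 2 contains a symbolic calculus, the properties of the dispersion relation and a sketch of the argument. We prove Theorem 1.3 in Section 3 and Proposition 1.4 in Section 4. Section 5 treats the particles.

### 1.3. Notation

We write $\hat f(k)=\int fe^{-ik\cdot x}dx$ and $\langle k\rangle=(1+|k|^2)^{1/2}$. A Fourier multiplier $m(D)$ is often written $m$. We use $(Du)_{ij}=\partial_ju_i$, and matrices carry the operator norm. The symbol $\|\cdot\|$ denotes the $L^2$ norm or the operator norm on $L^2$. A bound in $C^\infty$ means a bound on every derivative. Constants never depend on $t$, $N$, $\varepsilon$, or the parameter $\delta$ of Section 4.

## 2. Preliminaries

### 2.1. Symbolic calculus

A *weight* is a positive function $m$ on $\mathbb R^d$, possibly depending on the parameters, such that $m(k')\le Cm(k)\langle k-k'\rangle^C$. Sums, products and real powers of weights are weights. For weights $m$ and $\ell\le1$, let $S(m,\ell)$ be the class of symbols on $\mathbb T^d\times\mathbb R^d$ with

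$$
|\partial_x^{\alpha'}\partial_k^\alpha A(x,k)|\le C_{\alpha,\alpha'}\,m(k)\,\ell(k)^{|\alpha|}.
$$

We define $\operatorname{Op}(A)e^{ik\cdot x}=A(x,k)e^{ik\cdot x}$ for $k\in2\pi\mathbb Z^d$. We abbreviate $S(m)=S(m,\langle k\rangle^{-1/2})$. The notation $\mathcal O(m)$ stands for an operator, possibly matrix-valued, with symbol in $S(m)$. Finally, for a time-dependent symbol we set

$$
\dot A=\partial_tA+u\cdot\nabla_xA-\nabla_x(u\cdot k)\cdot\nabla_kA .
$$

The following facts are standard. We include the proof to make the uniformity in the parameters clear.

**Lemma 2.1.** *Let $A\in S(m,\ell)$ and $A'\in S(m',\ell)$ be scalar.*

1. *$\|\operatorname{Op}(A)\|\le C\sup m$.*
2. *$\operatorname{Op}(A)\operatorname{Op}(A')$ has symbol $AA'-i\nabla_kA\cdot\nabla_xA'$ modulo $S(mm'\ell^2,\ell)$.*
3. *$\operatorname{Op}(A)^*$ has symbol $\bar A$ modulo $S(m\ell,\ell)$.*
4. *If $A,\partial_tA\in S(m)$, then $[D_t,\operatorname{Op}(A)]=\operatorname{Op}(\dot A)+\mathcal O(m)$.*

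*Proof.* Let $\hat A(l,k)$ be the Fourier coefficients in $x$, which decay rapidly in $l$. The first claim follows from $\operatorname{Op}(A)=\sum_le^{il\cdot x}\hat A(l,D)$. The product and the adjoint have symbols

$$
\sum_lA(x,k+l)\hat A'(l,k)e^{il\cdot x},\qquad \sum_l\overline{\hat A(-l,k+l)}\,e^{il\cdot x}.
$$

Apply Taylor's formula to the argument $k+l$. The weight property costs only powers of $\langle l\rangle$, so the second and third claims follow. The fourth follows from the second, since $u\cdot\nabla=\operatorname{Op}(iu\cdot k)$ and $iu\cdot k\in S(\langle k\rangle)$. ∎

If a scalar $A\in S(m)$ vanishes for $\varepsilon|k|\le1/2$, then also $A\in S((\varepsilon\langle k\rangle)^{1/2}m)$. Hence, for every $A'\in S(m')$,

$$
\begin{aligned}
&\operatorname{Op}(A)\operatorname{Op}(A')\ \text{ and }\ \operatorname{Op}(A')\operatorname{Op}(A)\ \text{ both equal }\ \operatorname{Op}(AA')+\mathcal O(\varepsilon^{1/2}mm'),\\
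&\operatorname{Op}(A)^*=\operatorname{Op}(\bar A)+\mathcal O(\varepsilon^{1/2}m).
\end{aligned}\tag{2.1}
$$

### 2.2. The displacement equations

Let $(\rho,u)$ be a smooth flow and $g=D_tu$. Suppose that

$$
D_t\xi=Du\,\xi+w,\qquad D_tw=-Du\,w+E. \tag{2.2}
$$

Put $r=-\operatorname{div}(\rho\xi)$ and $\Pi=w+(Du-Du^T)\xi=D_t\xi-Du^T\xi$. Then

$$
D_t^2\xi=Dg\,\xi+E,\qquad (D_t+Du^T)\Pi=(Dg-Dg^T)\xi+E,\qquad \partial_tr+\operatorname{div}(ru+\rho w)=0. \tag{2.3}
$$

The first two identities follow from $D_tDu=Dg-(Du)^2$. The second is a linearised form of Kelvin's theorem. The third follows from

$$
\frac d{dt}\int\rho\,\xi\cdot\nabla\varphi=\int\rho\,\xi\cdot\nabla(u\cdot\nabla\varphi)+\int\rho\,w\cdot\nabla\varphi,\qquad \varphi\in C^\infty(\mathbb T^d).
$$

### 2.3. Properties of the dispersion relation

For a smooth radial multiplier $\vartheta$ and a number $M\ge1$, set

$$
\omega^2=\langle k\rangle^2(a+\kappa|k|^2)\vartheta^2,\qquad \Omega=(\omega^2+M^2)^{1/2}.
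$$

We will use two families of multipliers. Both satisfy, for all $\alpha$,

$$
0\le\vartheta\le C,\qquad |\partial^\alpha\vartheta|\le C_\alpha\vartheta^{1/2}\langle k\rangle^{-|\alpha|},\qquad |\partial^\alpha(\Omega^2)|\le C_\alpha\Omega^2\ell_0^{|\alpha|},\qquad \ell_0:=(\Omega+\langle k\rangle)^{-1/2}. \tag{H}
$$

Under (H) we have $M\le\Omega\le CM\langle k\rangle^2$, and $\Omega$ is a weight. Indeed, if $|k-k'|\le\frac12\langle k\rangle^{1/2}$, then $\Omega(k')\le C\Omega(k)$ because $|\nabla\log\Omega|\le C\langle k\rangle^{-1/2}$. Otherwise $\Omega(k')/\Omega(k)\le C\langle k'\rangle^2\le C\langle k-k'\rangle^4$. It follows that $\Omega^p\in S(\Omega^p,\ell_0)$ for every real $p$.

If $\kappa>0$, then $\langle k\rangle^2\vartheta\le C\Omega$, so $\langle k\rangle\vartheta\in S(\Omega^{1/2})$. If $\kappa=0$, then $K=0$. In both cases

$$
\langle D\rangle K\langle D\rangle=\mathcal O(\Omega),\qquad G+K=\mathcal O(\langle k\rangle^2). \tag{2.4}
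$$

**Lemma 2.2.** *Let $\vartheta$ and $M$ be as in Theorem 1.3, and let $\varepsilon$ be small. Put $s=\varepsilon|k|$ and $\lambda=s\partial_s\log\Omega$. Then* (H) *holds, and $\Omega=M$ for $s\ge1$. Moreover, there are fixed $\frac12<s_0<s_1<1$ such that, for $|\alpha|\ge1$:*

1. *if $s\le s_1$, then $|\partial^\alpha\log\Omega|\le C_\alpha\langle k\rangle^{-|\alpha|}$;*
2. *if $s_0\le s\le1$, then $|\partial^\alpha\log\Omega|\le C_\alpha(\varepsilon M^2)^{|\alpha|}$ and*

$$
-CM^2\le\lambda\le0,\qquad |s\partial_s\lambda|\le C(M^2|\lambda|+1). \tag{2.5}
$$

*Proof.* The bounds on $\vartheta$ in (H) follow from Definition 1.1.

*Step 1. Near the edge.* For $\frac12\le s<1$ write $z=(1-s^2)^{-\gamma}$ and $\omega^2=e^{-h(s)}$. All derivatives of $h-2z$ of positive order are bounded uniformly in $\varepsilon$, and $\omega^2\le C\varepsilon^{-4}e^{-2z}$. Choose $s_0$ so that, on $[s_0,1)$, $h'\ge1$ and $h'$ is comparable to $z^{1+1/\gamma}$. On this interval $|h^{(j)}|\le C_j(h')^j$, and therefore

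$$
|\partial_s^j(\omega^2)|\le C_j(h')^j\omega^2 .
$$

If $z\le4\log(1/\varepsilon)$, then $h'\le CM^2$. Otherwise $(h')^j\omega^2\le C_j\varepsilon^{-4}e^{-z}\le C_j$. In either case,

$$
(h')^j\omega^2\le C_jM^{2j}\Omega^2,\qquad (h')^2\omega^2\le CM^2h'\omega^2+C .
$$

These bounds prove the second item, because

$$
\lambda=-\frac{sh'\omega^2}{2\Omega^2},\qquad s\partial_s\lambda=\lambda-2\lambda^2+\frac{s^2\partial_s^2(\omega^2)}{2\Omega^2}.
$$

We now check the last bound of (H) in this region. Where $\Omega\le1/\varepsilon$, it follows from $\varepsilon M^2\le C\varepsilon^{1/2}\le C\ell_0$. Where $\Omega\ge1/\varepsilon$, the quantities $\omega$ and $\Omega+\langle k\rangle$ are comparable, and we use $\varepsilon h'\omega^{1/2}\le Ch'e^{-z/2}\le C$.

*Step 2. Away from the edge.* Let $s_1=(1+s_0)/2$. Let $p=2$ if $\kappa>0$ and $p=1$ if $\kappa=0$. For $s\le s_1$, $\Omega$ is comparable to $M+\langle k\rangle^p$, and $\omega^2$ is the product of $\hat\theta(\varepsilon k)^2$ and a polynomial of degree $2p$.

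The derivatives of order $j\le2p$ of the polynomial are bounded by $C\langle k\rangle^{2p-j}$. This is at most $C\Omega^2\langle k\rangle^{-j}$, and also at most $C\Omega^{2-j/2}$. Each derivative of $\hat\theta(\varepsilon k)^2$ gives a factor $\varepsilon\le C\min(\langle k\rangle^{-1},\Omega^{-1/2})$. Since $\langle k\rangle\le C\Omega$ here, the first item and (H) follow. ∎

### 2.4. Sketch of proof

This subsection is only a guide. A sound wave behaves like an oscillator $R''+\omega(t)^2R=0$, where the strain changes the wave number at a bounded rate $\sigma$. As in [6], we replace $\omega$ by $\Omega$, at the cost of a growth rate $M$. The energy can then grow at the rate $|\sigma\lambda|$, which reaches $M^2\gg\log(1/\varepsilon)$. This does not give a polynomial bound.

We use instead the wave action [4], that is, the energy divided by the frequency, with the correction that appears in Lewis's invariant [18]:

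$$
\Omega R^2+\frac1\Omega\Big(R'+\frac{\sigma\lambda}2R\Big)^2 .
$$

Its growth rate is at most $CM+CM^2\sigma^2|\lambda|/\Omega$. Near the edge $\lambda\le0$, so the second term is, up to $O(M)$, the time derivative of $CM^2\sigma/\Omega$. This last quantity is itself $O(M)$. An exponential weight, in the manner of Doi [9], therefore leaves a total growth of $e^{CM}$.

For the particles we combine stability with consistency, as is done for vortex methods [1]. Band limitation makes the quadrature errors as small as the initial preparation allows. Following Strang [25], an accurate approximate solution then absorbs the nonlinear terms.

## 3. Stability of the nonlocal problem

### 3.1. Symmetrisation

Let $\mathcal N=\nabla\langle D\rangle^{-1}$, so that $\mathcal N^*=-\langle D\rangle^{-1}\operatorname{div}$. Let $\mathbb P$ be the Leray projection, equal to the identity on constants. Both have symbols in $S(1,\langle k\rangle^{-1})$, so their commutators with $D_t$ are $\mathcal O(1)$. For a smooth solution of (L), define

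$$
R=\mathcal N^*(\rho\xi)=\langle D\rangle^{-1}r,\qquad P=\rho^{-1}\mathcal N^*(\rho w),
$$

$$
Z_1=\Omega^{1/2}\rho^{-1/4}R,\qquad Z_2=\Omega^{-1/2}\rho^{1/4}P,\qquad Z_3=\big(\mathbb P\xi,\ \mathbb P\Pi,\ \langle D\rangle^{-4}\xi,\ \langle D\rangle^{-4}w\big).
$$

We also set

$$
H=\Omega^{1/2}\rho^{1/2}\Omega^{1/2},\qquad \beta=\operatorname{Op}\big(\dot\Omega/(2\Omega)\big).
$$

Products denote compositions of operators in the order written. In particular, $H$ is symmetric.

**Lemma 3.1.** *Assume* (H). *Then $(\xi,w)=\mathcal O(\Omega^{1/2})Z$, and*

$$
\begin{aligned}
D_tZ_1&=HZ_2+\beta Z_1+\mathcal O(1)Z_1,\\
D_tZ_2&=-HZ_1-\beta Z_2+\mathcal O(M)Z_1+\mathcal O(1)(Z_2,Z_3,f),\\
D_tZ_3&=\mathcal O(1)(Z_1,Z_3,f).
\end{aligned}\tag{3.1}
$$

*Proof.* *Step 1. Recovering $\xi$ and $w$.* Every vector field $v$ satisfies

$$
v=\mathbb Pv+\mathcal O(1)\mathcal N^*v,\qquad \mathcal N^*v=\rho^{-1}\mathcal N^*(\rho v)+\mathcal O(\langle k\rangle^{-1})v .
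$$

Iterating four times gives $v=\mathcal O(1)\big(\mathcal N^*(\rho v),\mathbb Pv,\langle D\rangle^{-4}v\big)$. Since $\mathbb Pw=\mathbb P\Pi+\mathcal O(1)\xi$, we obtain

$$
\xi=\mathcal O(1)(R,Z_3),\qquad w=\mathcal O(1)(P,R,Z_3). \tag{3.2}
$$

Also $R=\mathcal O(\Omega^{-1/2})Z_1$ and $P=\mathcal O(\Omega^{1/2})Z_2$. This proves the first claim.

*Step 2. The equation for $Z_3$.* First, $D_t(\mathbb P\xi)=\mathbb P\Pi+\mathcal O(1)\xi$. Next, $(D_t+Du^T)\nabla\varphi=\nabla D_t\varphi$, and $\Pi-\mathbb P\Pi$ is a gradient. Projecting the second identity of (2.3) therefore gives

$$
\mathbb P(D_t+Du^T)\mathbb P\Pi=\mathcal O(1)(\xi,f),\qquad\text{hence}\qquad D_t(\mathbb P\Pi)=\mathcal O(1)(\mathbb P\Pi,\xi,f).
$$

For the last two components we apply $\langle D\rangle^{-4}$ to (L) and use $\langle D\rangle^{-4}\nabla(G+K)r=\mathcal O(1)R$. With (3.2), this gives the third equation.

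*Step 3. The equations for $R$ and $P$.* The last identity of (2.3) gives

$$
D_tR=\rho P+\mathcal O(1)R .
$$

Lemma 2.1 with $\ell=\langle k\rangle^{-1}$ gives $\mathcal N^*\rho\,\mathcal N=\rho+\mathcal O(\langle k\rangle^{-2})$. Indeed, $|k|^2/\langle k\rangle^2=1-\langle k\rangle^{-2}$, and the first-order term involves only the gradient of this function. By (2.4),

$$
\nabla(G+K)r=\mathcal N\big(\Omega^2-M^2+\mathcal O(\Omega)\big)R .
$$

We apply $\rho^{-1}\mathcal N^*\rho$ to the equation for $w$. Since $M^2+\Omega^2\langle k\rangle^{-2}\le CM\Omega$, we find

$$
D_tP=-\Omega^2R+\mathcal O(M\Omega)R+\mathcal O(1)(P,Z_3,f).
$$

*Step 4. Conclusion.* By Lemma 2.1, $[D_t,\Omega^{\pm1/2}]=(\pm\beta+\mathcal O(1))\Omega^{\pm1/2}$. Step 3 then gives the first equation of (3.1). It also gives the second, with $H$ replaced by

$$
H'=\Omega^{-1/2}\rho^{1/4}\Omega^2\rho^{1/4}\Omega^{-1/2}.
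$$

We expand both operators using Lemma 2.1 with $\ell=\ell_0$. Modulo $S(\Omega\ell_0^2,\ell_0)\subset S(1)$, each has a symbol of the form

$$
\sqrt\rho\,\Omega\,\big(1-i\,c_0\,\nabla_k\log\Omega\cdot\nabla_x\log\rho\big).
$$

For $H$ the constant is $c_0=\frac12\cdot\frac12$. For $H'$ it is $c_0=-\frac12\cdot\frac12+2\cdot\frac14$. These agree, so $H'=H+\mathcal O(1)$. ∎

### 3.2. Crossing the band edge. Proof of Theorem 1.3

We use the notation of Lemma 2.2. Let $\sigma=-k\cdot Du\,k/|k|^2$. For a radial multiplier $m$ we have $\dot m=\sigma\,s\partial_sm$. Both $\sigma$ and $\dot\sigma$ are homogeneous of degree zero in $k$, and uniformly smooth on $|k|=1$.

Choose smooth cut-offs $\zeta(s),\zeta_0(s)\in[0,1]$ such that

$$
\zeta=0\text{ for }s\le s_0,\quad \zeta=1\text{ for }s\ge s_1,\qquad \zeta_0=0\text{ for }s\le\tfrac12,\quad \zeta_0=1\text{ for }s\ge s_0 .
$$

Lemma 2.2 gives $\zeta\lambda\in S(M^2)$ and

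$$
\beta=\beta_*+\mathcal O(1),\qquad \beta_*=\operatorname{Op}(\zeta\sigma\lambda/2).
$$

We will repeatedly use that $\varepsilon^{1/2}M^j\le C_j$ for every $j$.

*Step 1. Correcting the momentum.* Set

$$
\mathcal C=\operatorname{Op}\Big(\frac{\zeta\sigma\lambda}{2\sqrt\rho\,\Omega}\Big)=\mathcal O(M^2/\Omega),\qquad Y=Z_2+\mathcal CZ_1 .
$$

In particular $\mathcal C=\mathcal O(M)$. By (2.1), both $H\mathcal C$ and $\mathcal CH$ equal $\beta_*+\mathcal O(1)$. Substituting $Z_2=Y-\mathcal CZ_1$ in (3.1) gives

$$
\begin{aligned}
D_tZ_1&=HY+\mathcal O(1)Z_1,\\
D_tY&=-HZ_1+\big(\beta_*\mathcal C+[D_t,\mathcal C]\big)Z_1+\mathcal O(M)(Z_1,Y,Z_3)+\mathcal O(1)f .
\end{aligned}
$$

In $[D_t,\mathcal C]$, the term in which the derivative falls on $\sigma/\sqrt\rho$ is $\mathcal O(M)$. Hence

$$
\beta_*\mathcal C+[D_t,\mathcal C]=\operatorname{Op}\big(\rho^{-1/2}\sigma^2\psi\big)+\mathcal O(M),\qquad \psi=\frac{\zeta^2\lambda^2}{4\Omega}+s\partial_s\Big(\frac{\zeta\lambda}{2\Omega}\Big).
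$$

*Step 2. Factorising the remaining term.* Let

$$
\chi=\Big(1-\frac{M^2\zeta\lambda}{\Omega}\Big)^{1/2}\ge1,\qquad \Gamma=\operatorname{Op}(\zeta_0\sigma\chi),\qquad \mathcal B=\operatorname{Op}\big(\rho^{-1/2}\psi/\chi^2\big).
$$

By (2.5), and because $\lambda$ is bounded on the support of $\zeta'$, we have $|\psi|\le C\chi^2$. Thus $\mathcal B$ is a bounded function times a bounded multiplier, and $\|\mathcal B\|\le C_0$ with $C_0$ independent of $\varepsilon$.

The functions $\psi$ and $\chi^2-1$ are supported in $s_0\le s\le1$, and their derivatives of order $j\ge0$ are bounded by $C_jM^3(\varepsilon M^2)^j$. Since $\chi\ge1$ and $\varepsilon M^5\le C\varepsilon^{1/2}$, both $\chi$ and $\psi/\chi^2$ belong to $S(M^3)$. Therefore (2.1) gives

$$
\operatorname{Op}(\rho^{-1/2}\sigma^2\psi)=\Gamma^*\mathcal B\Gamma+\mathcal O(1),\qquad \operatorname{Op}(\zeta_0^2\sigma^2\chi^2)=\Gamma^*\Gamma+\mathcal O(1). \tag{3.3}
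$$

So $U=(Z_1,Y,Z_3)$ solves $D_tU=\mathcal AU+\mathcal O(1)f$, where

$$
\mathcal A=\begin{pmatrix}0&H&0\\-H+\Gamma^*\mathcal B\Gamma&0&0\\0&0&0\end{pmatrix}+\mathcal O(M).
$$

Since $H$ is symmetric, every $W\in L^2$ satisfies

$$
\operatorname{Re}\langle\mathcal AW,W\rangle\le C_0\|\Gamma W\|^2+CM\|W\|^2 . \tag{3.4}
$$

*Step 3. The weight.* Define the scalar operator

$$
Q=\operatorname{Op}\big(-C_0M^2\zeta\sigma/\Omega\big)=\mathcal O(M^2/\Omega),\qquad \|Q\|\le CM .
$$

We have $(1/\Omega)^{\cdot}=-\sigma\lambda/\Omega$. The terms in which the derivative falls on $\zeta\sigma$ are $\mathcal O(M)$. By Lemma 2.1 and (3.3),

$$
[D_t,Q]=C_0\operatorname{Op}\big(\sigma^2M^2\zeta\lambda/\Omega\big)+\mathcal O(M)=-C_0\Gamma^*\Gamma+\mathcal O(M). \tag{3.5}
$$

Let $\mathcal X$ be either $\mathcal A$ or $[D_t,Q]$. Both are $\mathcal O(M^9\Omega)$, and they are bounded operators for fixed $\varepsilon$. By (2.1), $\|[Q,\mathcal X]\|\le C\varepsilon^{1/2}M^{11}$. Since $M=o(\log1/\varepsilon)$, for $0\le\tau\le1$ and small $\varepsilon$ we get

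$$
\|e^{\tau Q}\mathcal Xe^{-\tau Q}-\mathcal X\|\le e^{2\|Q\|}\,\|[Q,\mathcal X]\|\le1 . \tag{3.6}
$$

*Step 4. Conclusion.* The operator $Q$ is bounded on every Sobolev space, so $W=e^QU$ is smooth. It satisfies

$$
D_tW=\Big(e^Q\mathcal Ae^{-Q}+\int_0^1e^{\tau Q}[D_t,Q]e^{-\tau Q}\,d\tau\Big)W+e^Q\mathcal O(1)f .
$$

We take the scalar product with $W$ and use (3.6). The terms containing $\Gamma$ in (3.4) and (3.5) cancel, and the transport term contributes at most $C\|W\|^2$. Therefore

$$
\frac d{dt}\|W\|^2\le CM\|W\|^2+e^{CM}\|f\|\,\|W\|,\qquad W(0)=0 .
$$

Finally, $\|r\|_{H^{-1}}=\|R\|\le C\|Z_1\|\le e^{CM}\|W\|$. Grönwall's lemma finishes the proof. ∎

## 4. From the local to the nonlocal system. Proof of Proposition 1.4

We first solve the linearised local equations.

**Lemma 4.1.** *Let $\vartheta\equiv1$. For every smooth flow and every smooth $f$, the system* (L) *has a smooth solution on $[0,T]$.*

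*Proof.* Take first $\vartheta=(1+\delta|k|^2)^{-1}$ with $0<\delta\le1$, and $M=1$. For fixed $\delta$, the map $\xi\mapsto\nabla(G+K)\operatorname{div}(\rho\xi)$ is bounded on every Sobolev space. So (L) is a bounded perturbation of a transport system, and it has a smooth solution.

Uniformly in $\delta$,

$$
|\partial^\alpha\vartheta|\le C_\alpha\vartheta\langle k\rangle^{-|\alpha|},\qquad |\partial^\alpha(\Omega^2)|\le C_\alpha\Omega^2\langle k\rangle^{-|\alpha|},\qquad \Omega\le C\langle k\rangle^2 .
$$

Hence (H) holds and $\beta=\mathcal O(1)$. For $j\in\mathbb N$ we have $H^{\pm j}=\mathcal O(\Omega^{\pm j})$ and $[D_t,H^j]=\mathcal O(\Omega^j)$. We apply $H^j$ to (3.1). It commutes with the skew-symmetric part, so

$$
\frac d{dt}\|H^jZ\|^2\le C_j\|H^jZ\|^2+C_j\|\langle D\rangle^{2j}f\|^2 .
$$

Thus $\Omega^j(\xi,w)$ is bounded in $L^\infty(0,T;L^2)$ for every $j$, uniformly in $\delta$.

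As $\delta\to0$, $\Omega$ increases to a function bounded below by a positive multiple of $\langle k\rangle$. Any weak-$*$ limit therefore solves (L) with $\vartheta\equiv1$ and is bounded in every Sobolev space. The equations then give smoothness in time. ∎

*Proof of Proposition 1.4.* *Step 1. Correctors.* Let $J=5d+10$. Since $\hat\theta$ is smooth and radial, there are constants $c_j$ such that

$$
\theta_\varepsilon*\varphi=\varphi+\sum_{j=1}^Jc_j\varepsilon^{2j}\Delta^j\varphi+O(\varepsilon_*)
$$

in $C^\infty$, uniformly for $\varphi$ in bounded sets of $C^\infty$. We insert

$$
\tilde\rho^\varepsilon=\rho+\sum_{j=1}^J\varepsilon^{2j}\rho_j,\qquad u^\varepsilon=u+\sum_{j=1}^J\varepsilon^{2j}u_j
$$

in the continuity equation and the nonlocal momentum equation, and expand in $\varepsilon^2$. The terms of order zero give (EK). Those of order $\varepsilon^{2j}$ give

$$
\begin{aligned}
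&\partial_t\rho_j+\operatorname{div}(\rho_ju+\rho u_j+\mathsf m_j)=0,\qquad \mathsf m_j=\sum_{0<i<j}\rho_iu_{j-i},\\
&D_tu_j+Du\,u_j+\nabla\big(a-\kappa\Delta+F''(\rho)\big)\rho_j=f_j,
\end{aligned}
$$

where $f_j$ is smooth and depends only on earlier terms. We impose zero initial data, so that $\mathsf m_j(0)=0$.

Apply Lemma 4.1 with $c=F''(\rho)$ and $f=f_j+(D_t+Du)(\mathsf m_j/\rho)$. By (2.3), the functions $\rho_j=r$ and $u_j=w-\mathsf m_j/\rho$ solve the system above. This defines all the correctors by induction, and both nonlocal equations then hold up to $O(\varepsilon_*)$ in $C^\infty$.

*Step 2. Exact conservation of mass.* Let $\rho^\varepsilon$ solve the continuity equation with velocity $u^\varepsilon$ and initial value $\rho_0$. The flows $(\rho^\varepsilon,u^\varepsilon)$ are uniformly smooth, and $\rho^\varepsilon-\tilde\rho^\varepsilon=O(\varepsilon_*)$ in $C^\infty$ by integration along characteristics. Convolution with $\theta_\varepsilon$ is uniformly bounded on every Sobolev space. Hence $\mathfrak F_\varepsilon[\rho^\varepsilon]-\mathfrak F_\varepsilon[\tilde\rho^\varepsilon]=O(\varepsilon_*)$ in $C^\infty$ as well. ∎

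## 5. The particle limit

### 5.1. Quadrature of oscillatory functions

**Lemma 5.1.** *Fix $0<B'<B$. Let $\varphi=\varphi_0e^{i\Phi/\varepsilon}$ be periodic, where $\varphi_0$ and $\nabla\Phi$ are periodic and bounded in $C^\infty$, $\Phi$ is real, and $|\nabla\Phi|\le B'$. Then, for every $j$,*

$$
\sum_{|l|\ge B/\varepsilon}|\hat\varphi(l)|\le C_j\varepsilon^j . \tag{5.1}
$$

*Consequently, for $B$-prepared data,*

$$
\Big|\int\varphi\,d(\mu_0-\rho_0)\Big|\le C\varepsilon^{-d/2}\varepsilon_* . \tag{5.2}
$$

*Proof.* For $|l|\ge B/\varepsilon$, the gradient of the phase $(\Phi/\varepsilon-l\cdot y)/|l|$ has length at least $1-B'/B$ and is bounded in $C^\infty$. Repeated integration by parts gives $|\hat\varphi(l)|\le C_j|l|^{-j}$ for all $j$, which proves (5.1).

For (5.2), expand $\varphi$ in Fourier series. The frequencies $|l|\le B/\varepsilon$ contribute at most $C\varepsilon_*\varepsilon^{-d/2}\|\varphi\|$, by the Cauchy–Schwarz inequality. For the others we use (5.1) and $|\hat\mu_0-\hat\rho_0|\le2$. ∎

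### 5.2. Convergence of the trajectories. Proof of Theorem 1.6(i)

In Steps 1–4, we write $(\rho,u)$ for the flow $(\rho^\varepsilon,u^\varepsilon)$ of Proposition 1.4, $X$ for its flow map, and $g=D_tu$. For small $\varepsilon$ we still have $2|D_yX|\le B'$ for a fixed $B'<B$. Set

$$
E=\mathfrak F_\varepsilon[\mu]-\mathfrak F_\varepsilon[\rho],\qquad \mathsf e(t)=\varepsilon_*+\sup_{t'\le t}\sum_k|\hat E(t',k)|,\qquad \nu=5d+9 .
$$

The field $E$ has only frequencies $|k|<1/\varepsilon$, and $\varepsilon_*=\varepsilon^{2\nu+2}$. The function $\mathsf e$ is continuous. Definition 1.5 gives $\mathsf e(0)\le C\varepsilon^{-2d-3}\varepsilon_*\le\varepsilon^{\nu+2}$. We work on the largest initial subinterval of $[0,T]$ on which

$$
\mathsf e(t)\le3\varepsilon^{\nu+2}. \tag{5.3}
$$

*Step 1. Linearising the trajectories.* Lift the trajectories to $\mathbb R^d$, and put $y_i=x_i(0)$ and $\eta_i=x_i-X(t,y_i)$. Then $\eta_i(0)=0$, $|\dot\eta_i(0)|\le\varepsilon_*$, and

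$$
\ddot\eta_i=g(t,x_i)-g(t,X(t,y_i))+E(t,x_i)+O(\varepsilon_*).
$$

Grönwall's lemma gives

$$
|\eta_i(t)|+|\dot\eta_i(t)|\le C\mathsf e(t). \tag{5.4}
$$

Let $(\xi,w)$ solve (2.2) with this field $E$ and zero initial data. Put $r=-\operatorname{div}(\rho\xi)$ and $\eta(t,y)=\xi(t,X(t,y))$. By (2.3), $\ddot\eta=Dg(t,X)\eta+E(t,X)$. Hence

$$
\eta(t,y)=\int_0^t\sum_{|k'|<1/\varepsilon}\Psi(t,t',y)\,\hat E(t',k')\,e^{ik'\cdot X(t',y)}\,dt', \tag{5.5}
$$

where the Green matrix $\Psi$ of this linear equation is bounded in $C^\infty$. Since $|DE|\le\mathsf e/\varepsilon$, comparing the equations for $\eta_i$ and $\eta$ gives

$$
|\eta_i(t)-\eta(t,y_i)|\le C(\varepsilon^{-1}\mathsf e^2+\varepsilon_*). \tag{5.6}
$$

*Step 2. Replacing sums by integrals.* Let $|k|\le1/\varepsilon$. By (5.4), (5.6) and Taylor's formula,

$$
\hat\mu(t,k)=\int(1-ik\cdot\eta)\,e^{-ik\cdot X(t,y)}\,d\mu_0(y)+O(\varepsilon^{-2}\mathsf e^2+\varepsilon^{-1}\varepsilon_*).
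$$

The same integral taken against $\rho_0\,dy$ equals $\hat\rho(t,k)+\hat r(t,k)$. By (5.5), the integrand is a superposition of functions as in Lemma 5.1, with total weight at most $1+C\mathsf e/\varepsilon\le C$. Their phases are

$$
\Phi(y)=\varepsilon k'\cdot X(t',y)-\varepsilon k\cdot X(t,y),\qquad |\nabla\Phi|\le B' .
$$

So (5.2) gives

$$
|\hat\mu-\hat\rho-\hat r|(t,k)\le C\varepsilon^{-d-2}(\mathsf e^2+\varepsilon_*). \tag{5.7}
$$

Stopping Taylor's formula at order zero, we also obtain

$$
|\hat\mu-\hat\rho|(t,k)\le C(\varepsilon^{-1}\mathsf e+\varepsilon^{-d/2}\varepsilon_*)\le C\varepsilon^{-d}\mathsf e .
$$

Therefore $\|\theta_\varepsilon*(\mu-\rho)\|_{L^\infty}\le C\varepsilon^{-2d}\mathsf e\le1$.

*Step 3. Linearising the force.* Take $c=F''(\theta_\varepsilon*\rho)$ in the definition of $K$. By Taylor's formula,

$$
E=-\nabla(G+K)(\mu-\rho)-\nabla\theta_\varepsilon*\mathcal R,\qquad \|\mathcal R\|_{L^\infty}\le C\varepsilon^{-4d}\mathsf e^2 .
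$$

Thus $(\xi,w)$ solves (L) with

$$
f=E+\nabla(G+K)r=-\nabla(G+K)(\mu-\rho-r)-\nabla\theta_\varepsilon*\mathcal R .
$$

The operator $\nabla(G+K)$ sees only the frequencies $|k|<1/\varepsilon$, and its norm is at most $C\varepsilon^{-3}$. Hence (5.7) implies

$$
\|f(t)\|\le C\varepsilon^{-4d-5}\big(\mathsf e(t)^2+\varepsilon_*\big).
$$

*Step 4. Closing the estimate.* By the Cauchy–Schwarz inequality and Theorem 1.3,

$$
\sum_k|\hat E(t,k)|\le C\varepsilon^{-d/2}\big(\varepsilon^{-4}\|r(t)\|_{H^{-1}}+\|f(t)\|\big)\le Ce^{CM}\varepsilon^{d/2}\,\varepsilon^{-\nu}\big(\mathsf e(t)^2+\varepsilon_*\big).
$$

Since $e^{CM}\varepsilon^{d/2}\to0$, for small $\varepsilon$ this and (5.3) give

$$
\mathsf e\le\varepsilon^{-\nu}(\mathsf e^2+\varepsilon_*)\le(1+9\varepsilon^2)\,\varepsilon^{\nu+2}\le2\varepsilon^{\nu+2}.
$$

By continuity, (5.3) holds on all of $[0,T]$.

*Step 5. Conclusion.* By (5.4), the particles follow the flow of $u^\varepsilon$ with error $O(\varepsilon^{\nu+2})$ in position and velocity. Since $u^\varepsilon-u=O(\varepsilon^2)$ in $C^\infty$, this proves (1.1).

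We return to the notation of the theorem. By (1.1), the average in (1.2) equals

$$
\int\varphi\big(X(t,y),u(t,X(t,y))\big)\,d\mu_0(y)+O(\varepsilon^2).
$$

Estimate (5.2) with $\Phi=0$ replaces $\mu_0$ by $\rho_0$. Since $X(t,\cdot)$ transports $\rho_0$ to $\rho(t)$, we obtain (1.2). ∎

### 5.3. Fixed density. Proof of Theorem 1.6(ii) and Corollary 1.7

By Moser's theorem [20], two smooth positive densities of equal mass on a closed connected manifold are related by a smooth diffeomorphism. Let $X_0$ be a diffeomorphism of $\mathbb T^d$ that sends Lebesgue measure to $\rho_0\,dx$. Set

$$
\Lambda=\sup|DX_0|,\qquad n_0=\Big(\frac{(B+1)\Lambda}{2\pi}\Big)^d .
$$

For $N=L^d$, place the particles at the points $X_0(z)$, $z\in(L^{-1}\mathbb Z^d)/\mathbb Z^d$, with velocities $u_0(X_0(z))$.

Let $|k|\le B/\varepsilon$ and $\varphi=e^{-ik\cdot X_0}$. Summing the Fourier series of $\varphi$ over the grid gives

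$$
\hat\mu_0(k)-\hat\rho_0(k)=\sum_{l\in2\pi L\mathbb Z^d\setminus\{0\}}\hat\varphi(l).
$$

If $N\varepsilon^d\ge n_0$, all these frequencies satisfy $|l|\ge(B+1)\Lambda/\varepsilon$. We apply (5.1) with $B\Lambda$ and $(B+1)\Lambda$ in place of $B'$ and $B$. The sum is $O(\varepsilon^j)$ for every $j$, so the data are $B$-prepared for small $\varepsilon$. This proves Theorem 1.6(ii).

In the first case of Corollary 1.7 we have $V_\varepsilon(x)=\varepsilon^{-d-2}V^{\rm per}(x/\varepsilon)$. Since $n=N\varepsilon^d$,

$$
\frac{d^2x_i}{dt^2}=\frac1{n\varepsilon^3}\frac{d^2q_i}{d\tau^2}=-\frac1N\sum_j\nabla V_\varepsilon(x_i-x_j),
$$

which is (N). In the second case $V_\varepsilon(x)=\varepsilon^{-d}V^{\rm per}(x/\varepsilon)$, and the same identity holds with $n\varepsilon$ in place of $n\varepsilon^3$. Theorem 1.6 applies in both cases, with $\varepsilon^2=(n/N)^{2/d}$. ∎
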